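\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title[Optimality of uniform containment]{The uniform containment theorem for symbolic powers is optimal at every exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ein, Lazarsfeld and Smith, and Hochster and Huneke, proved that $I^{(Nr)}\subseteq I^r$
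for every ideal $I$ of points in $\PP^N$. We show that in characteristic $0$ the exponent $Nr$
cannot be lowered for any $N\geq2$ and $r\geq2$. In fact, for each $r_0$ there is a set of rational points
in $\PP^N$ such that $I^{(Nr-1)}$ is not contained in the integral closure of $I^r$ for any $2\leq r\leq r_0$.
This determines exactly which containments $I^{(m)}\subseteq I^r$ hold for all radical ideals of a given
bigheight, and it answers questions of Harbourne and Seceleanu and of Szemberg and Szpond.
We relate the result to Grifo's Conjecture, extend it to prime ideals, and end with some questions.
\end{abstract}


\maketitle

\section{Introduction}

The starting point for this paper is the work of Harbourne, Kettinger and Zimmitti \cite{HKZ}
on how badly containments of symbolic powers in ordinary powers can fail.
They study the asymptotic form of this problem. Here we study it one exponent at a time.

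Let $R=\KK[\PP^N]=\KK[x_0,\ldots,x_N]$, where $\KK$ is a field and $N\geq2$, and let $M=(x_0,\ldots,x_N)$.
The symbolic powers of a radical ideal $I$ are the ideals $I^{(m)}=\bigcap_P(I^mR_P\cap R)$,
where $P$ runs over the minimal primes of $I$. When $I=I(Z)$ is the ideal of a finite set $Z\subset\PP^N$,
the ideal $I^{(m)}$ is generated by the forms vanishing to order at least $m$ at each point of $Z$.
If $h$ is the bigheight of $I$ (so $h=N$ for points), the uniform containment theorem \cite{ELS,HoHu} says that
\begin{equation}\label{ELSHH}
I^{(hr)}\subseteq I^r\quad\text{for all } r\geq1.
\end{equation}

Much of the work on symbolic powers since then has asked whether \eqref{ELSHH} can be improved.
The asymptotic side of this question is measured by the {\it resurgence}
$$\rho(I)=\sup\Big\{\frac{m}{r}: I^{(m)}\not\subseteq I^r\Big\}\leq h.$$
Bocci and Harbourne \cite{BH} showed that $\rho(I)$ comes arbitrarily close to $h$ for star configurations.
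By \cite{HKZ}, the resurgence takes its largest possible value only if the asymptotic resurgence does,
and Bisui, H\`a and Mahato \cite{BHM} have recently proved that $\rho(I)<h$ for all radical ideals with $h\geq2$.
So for each such ideal, \eqref{ELSHH} can be improved once $r$ is large enough.

These results do not say whether the theorem itself can be improved. That is, given $h\geq2$ and $r\geq2$,
what is the least $m$ such that $I^{(m)}\subseteq I^r$ for {\it every} radical ideal of bigheight $h$?
Star configurations show that $m\geq hr-h+1$, and Harbourne conjectured that this value suffices \cite[\S8.4]{Primer}.
Dumnicki, Szemberg and Tutaj-Gasi\'nska \cite{DST} disproved the conjecture with a set of points in $\PP^2$ having
$I^{(3)}\not\subseteq I^2$, which settles the case $h=r=2$. Harbourne and Seceleanu \cite{HS} found
sets of points with $I^{(hr-h+1)}\not\subseteq I^r$ for various other $h$ and $r$, in positive characteristic.

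A counterexample to Harbourne's conjecture shows only that $m\geq hr-h+2$. For $h\geq3$ this leaves room
for a better theorem. Harbourne and Seceleanu \cite{HS} therefore asked whether $I^{(5)}\subseteq I^2$
holds for all finite sets of points in $\PP^3$, and Szemberg and Szpond \cite[\S6]{SS} asked whether
$I^{(Nr-1)}\subseteq I^r$ holds for all finite sets of points in $\PP^N$ when $N\geq3$.
We know of no earlier example, in any characteristic, with $h\geq3$ and $I^{(hr-1)}\not\subseteq I^r$.

Our main result (Theorem \ref{MT}) is that in characteristic $0$ no improvement is possible.
For every $N\geq2$ and every $r_0$ there is a finite set $Z\subset\PP^N$ of rational points whose ideal $I$ satisfies
\begin{equation}\label{main}
I^{(Nr-1)}\not\subseteq\overline{I^r}\quad\text{for all } 2\leq r\leq r_0,
\end{equation}
where the bar denotes integral closure. Hence the least $m$ asked for above is $hr$, for all $h,r\geq2$
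(Corollary \ref{CorUniform}). We can arrange that \eqref{main} remains true after multiplying the left side by any
given power of $M$. The same sets show that Johnson's refinement \cite{J} of \eqref{ELSHH},
\begin{equation}\label{Johnson}
I^{(hq+a_1+\cdots+a_q)}\subseteq I^{(a_1+1)}\cdots I^{(a_q+1)},
\end{equation}
is optimal whenever $q\geq2$ and all the $a_i$ are multiples of $h$.
We then discuss what this means for Grifo's Conjecture, and we show that \eqref{main} also occurs for prime ideals
(Theorem \ref{ThmPrime}). Some hypothesis on the characteristic is necessary; see Remark \ref{RemCharp}.

\subsection{Background}\label{bkgrnd}
We detect failures of containment by finding a point off $Z$ at which all low degree forms in $I(Z)$ vanish.
This device was used over finite fields in \cite{HS,DHNSST}. Write $\widehat R=\KK[[x_0,\ldots,x_N]]$.

\begin{lemma}\label{LemBasePoint}
Let $p_0\in\PP^N$, and let $J_1,\ldots,J_q\subseteq R$ be homogeneous ideals such that every form in $J_i$
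of degree less than $d_i$ vanishes at $p_0$. Let $H$ be a form with $H(p_0)\neq0$ and $\deg H<d_1+\cdots+d_q$.
Then $H$ is not integral over $J_1\cdots J_q\widehat R$. In particular, $H\notin\overline{J_1\cdots J_q}$.
\end{lemma}

\begin{proof}
Regard $p_0$ as a vector in $\KK^{N+1}$. The substitution $(x_0,\ldots,x_N)\mapsto Tp_0$ defines a homomorphism
$\widehat R\to\KK[[T]]$. It sends $J_1\cdots J_q$ into the integrally closed ideal $(T^{d_1+\cdots+d_q})$,
and it sends $H$ to $H(p_0)T^{\deg H}$, which is not in that ideal.
\end{proof}

We work with $\PP^N$ as a symmetric power of the line. Let $e_0=1,e_1,\ldots,e_N$ be the elementary symmetric
polynomials in $u_1,\ldots,u_N$, and let $S_d$ be the $\QQ$-vector space of symmetric polynomials in
$\QQ[u_1,\ldots,u_N]$ of degree at most $d$ in each variable. The substitution $x_i\mapsto e_i$ identifies
the forms of degree $d$ in $R$ with $S_d\otimes\KK$. It corresponds to the map
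$$\pi:\QQ^N\to\PP^N,\qquad \pi(v)=(1:e_1(v):\cdots:e_N(v)).$$
The Jacobian determinant of $(e_1,\ldots,e_N)$ is, up to sign, $\Delta=\prod_{k<l}(u_k-u_l)$.
So if $v$ has distinct coordinates, the order of vanishing of a form at $\pi(v)$ equals the order of vanishing
of the corresponding symmetric polynomial at $v$.

For $a\in\QQ$ the polynomial $g_a=\prod_k(u_k-a)\in S_1$ defines a hyperplane. Any $s$ of these hyperplanes
meet $N$ at a time in the points of a star configuration. Our set $Z$ is the union of such a configuration $Z_1$
and a second set $Z_2$. The product $G$ of the $s$ linear forms has multiplicity $N$ on $Z_1$.
We construct a form $F$ of degree $s+t$ with multiplicity at least $N-1$ on $Z_1$ and very high multiplicity on $Z_2$,
so that $G^{r-1}F\in I(Z)^{(Nr-1)}$. The main work is to choose $Z_2$ so that simple vanishing on it is almost
as expensive as vanishing to high order. More precisely, there will be a point $p_0$, with $F(p_0)G(p_0)\neq0$,
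such that a form in $I(Z)$ which is nonzero at $p_0$ has degree at least $s+t$ minus a constant independent of $t$.
Since $\deg G^{r-1}F=rs+t$ is much less than $r(s+t)$, Lemma \ref{LemBasePoint} then applies.

\section{Main results}

Until Theorem \ref{MT}, we fix integers $N\geq2$ and $m,n\geq1$, and we put
$$\mu=(N-1)m,\qquad t=n+N^3m.$$
For $a,b\in\QQ$ let
$$D_{a,b}=\prod_{k<l}\big((u_k-a)(u_l-a)-b\big)\in S_{N-1},\qquad Y_{a,b}=D_{a,b}^m\,S_{t-\mu}\subseteq S_t.$$
Note that $D_{a,0}=g_a^{N-1}$, so $Y_{a,0}=g_a^\mu S_{t-\mu}$.
We start with the degree estimate on which everything else depends.

\begin{lemma}\label{LemDegree}
Let $\Omega$ be a field of characteristic $0$ and let $0\leq d<N$. Let $\lambda_a:(S_t)^d\to\Omega$, for $a\in\QQ$,
be a family of $\QQ$-multilinear maps which is polynomial in $a$ of degree less than $n$.
If $\lambda_a$ vanishes on $(Y_{a,0})^d$ for every $a$, then $\lambda_a=0$ for every $a$.
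\end{lemma}

\begin{proof}
For $d=0$ the $\lambda_a$ are scalars and there is nothing to prove. For $d\geq1$ we use the following claim.
Suppose $\delta\geq1$ and $\ell_a:S_\delta\to\Omega$ is a nonzero polynomial family of linear maps with
$\ell_a(g_aS_{\delta-1})=0$ for all $a$. Then the family has degree at least $\delta$ in $a$.

To prove the claim, let $z_i=(-1)^ie_{N-i}$, so that $g_a=\sum_{i=0}^Na^iz_i$. The monomials of degree $\delta$
in the $z_i$ are a basis of $S_\delta$. Hence, for new variables $\xi_i$, the polynomial
$$\widehat\ell=\ell_a\big((\xi_0z_0+\cdots+\xi_Nz_N)^\delta\big)\in\Omega[a,\xi_0,\ldots,\xi_N]$$
is nonzero and has the same degree in $a$ as the family. By hypothesis it is killed by the derivation
$\partial=\sum_ia^i\,\partial/\partial\xi_i$. Put $\eta_i=\xi_i-a\xi_{i-1}$ for $1\leq i\leq N$.
Then $a,\xi_0,\eta_1,\ldots,\eta_N$ is another set of variables for the polynomial ring, and
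$\partial a=\partial\eta_i=0$, $\partial\xi_0=1$. It follows that
$\widehat\ell=\sum_{i\leq i_0}a^iq_i(\eta_1,\ldots,\eta_N)$, where the $q_i$ are forms of degree $\delta$ and
$q_{i_0}\neq0$. In the original variables, the coefficient of $a^{i_0+\delta}$ in $\widehat\ell$ is
$q_{i_0}(-\xi_0,\ldots,-\xi_{N-1})\neq0$. This proves the claim.

Call $(j_1,\ldots,j_d)\in\{0,\ldots,\mu\}^d$ {\it good} if $\lambda_a$ vanishes on
$g_a^{j_1}S_{t-j_1}\times\cdots\times g_a^{j_d}S_{t-j_d}$ for all $a$. We know that $(\mu,\ldots,\mu)$ is good
and want $(0,\ldots,0)$ to be good. So it is enough to show that a tuple is good if raising its $i$th entry by $1$
gives a good tuple. Fix $w_k\in S_{t-j_k}$ for $k\neq i$, and for $w\in S_{t-j_i}$ put
$$\ell_a(w)=\lambda_a(g_a^{j_1}w_1,\ldots,g_a^{j_i}w,\ldots,g_a^{j_d}w_d).$$
This family vanishes on $g_aS_{t-j_i-1}$. Its degree in $a$ is less than
$n+N(N-1)\mu\leq t-\mu\leq t-j_i$. By the claim it is zero, as required.
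\end{proof}

The next lemma concerns arbitrary functions. Its proof reduces to the case of exponential polynomials,
in the manner of spectral analysis on discrete abelian groups \cite{Le,LS}; we give the reduction in full.
For $2\leq c\leq N$, let $E_c$ be the space of polynomials in $\QQ[u_1,\ldots,u_c]$ of degree less than $n$
in each variable. For $a,b\in\QQ$ with $b\neq0$, let
$$C_{a,b}=\{v\in\QQ^c:(v_1-a)(v_2-a)=b\}.$$

\begin{lemma}\label{LemLabels}
Let $2\leq c\leq N$, and let $\Theta:(S_t)^c\to E_c$ be a function of $\gamma=(\gamma_1,\ldots,\gamma_c)$
with the following properties.
\begin{enumerate}
\item[(a)] $\Theta=\Theta_1+\cdots+\Theta_c$, where $\Theta_k$ does not depend on $\gamma_k$.
\item[(b)] If $b\neq0$ and $\gamma_1+\cdots+\gamma_c\in Y_{a,b}$, then the polynomial $\Theta(\gamma)$ vanishes on $C_{a,b}$.
\end{enumerate}
Then $\Theta=0$.
\end{lemma}

\begin{proof}
{\it Step 1: a finitely generated module.}
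Let $\Lambda$ be an additive subgroup of $S_t$. Write $[\gamma]$ for the basis elements of the group algebra
$\QQ[\Lambda^c]$, and $\iota_k:\Lambda\to\Lambda^c$ for the inclusion of the $k$th factor.
Let $A_\Lambda\subseteq\QQ[\Lambda^c]$ be the group algebra of the subgroup
$\{\gamma:\gamma_1+\cdots+\gamma_c=0\}$. Let $\mathfrak J\subseteq\QQ[\Lambda^c]$ be the ideal generated by the products
$$([\iota_1w_1]-1)\cdots([\iota_cw_c]-1),\qquad w_1,\ldots,w_c\in\Lambda.$$
Define $\mathcal M_\Lambda$ to be the quotient of $(\QQ[\Lambda^c]/\mathfrak J)\otimes E_c^*$ by the span of the elements
$$[\gamma]\otimes{\rm ev}_v\quad\text{with}\quad \gamma_1+\cdots+\gamma_c\in Y_{a,b},\quad v\in C_{a,b},\quad b\neq0,$$
where ${\rm ev}_v\in E_c^*$ is evaluation at $v$. This span is stable under $A_\Lambda$, so $\mathcal M_\Lambda$ is an
$A_\Lambda$-module. By (a) and (b), the rule $[\gamma]\otimes\xi\mapsto\xi(\Theta(\gamma))$ defines a linear functional
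on $\mathcal M_{S_t}$. It therefore suffices to show that $\mathcal M_{S_t}=0$.

If $\Lambda$ is finitely generated, then $\mathcal M_\Lambda$ is a finitely generated $A_\Lambda$-module.
Indeed, $\QQ[\Lambda^c]$ is generated as an $A_\Lambda$-algebra by finitely many elements $[\iota_1w]$.
Each of them is integral over $A_\Lambda$ modulo $\mathfrak J$, because
$$\prod_{k=1}^c\big([\iota_kw-\iota_1w]\,[\iota_1w]-1\big)\in\mathfrak J$$
and the elements $[\iota_kw-\iota_1w]$ are units of $A_\Lambda$.

\smallskip
{\it Step 2: an exponential polynomial.}
Suppose $\mathcal M_{S_t}$ has an element $\zeta\neq0$. Choose a maximal ideal $\mathfrak n$ of $A_{S_t}$ containing
the annihilator of $\zeta$, and let $\Omega=A_{S_t}/\mathfrak n$. For $1\leq k\leq c$, let
$\chi_k:S_t\to\Omega^*$ be the character sending $w$ to the class of $[\iota_1w-\iota_kw]$.
Let $X$ be the set $\{\chi_1,\ldots,\chi_c\}$. We claim that there are polynomial maps
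$\phi_\chi:S_t\to E_c\otimes\Omega$ of degree less than $c$, for $\chi\in X$, not all zero, such that
\begin{equation}\label{exppoly}
\sum_{\chi\in X}\chi(y)\,\phi_\chi(y)(v)=0\quad\text{whenever } b\neq0,\ y\in Y_{a,b},\ v\in C_{a,b}.
\end{equation}

Let $\Lambda$ be a finitely generated subgroup which spans $S_t$ and is so large that $\zeta$ is in the image of
$\mathcal M_\Lambda$. The annihilator of $\mathcal M_\Lambda$ kills $\zeta$, so it lies in $\mathfrak n$.
By Nakayama's Lemma, $\mathcal M_\Lambda\otimes_{A_\Lambda}\Omega\neq0$. Thus there is a nonzero $A_\Lambda$-linear map
$\mathcal M_\Lambda\to\Omega$. We view it as a nonzero function $\Theta':\Lambda^c\to E_c\otimes\Omega$.
This function satisfies (b), it is killed by $\mathfrak J$ (acting by translations), and
$$\Theta'(\gamma+\iota_kw)=\chi_k(w)^{-1}\,\Theta'(\gamma+\iota_1w)\quad\text{for all }\gamma\in\Lambda^c,\ w\in\Lambda.$$
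So the function $\vartheta(y)=\Theta'(\iota_1y)$ on $\Lambda$ is nonzero and is killed by
$\mathfrak m_{\chi_1}\cdots\mathfrak m_{\chi_c}$, where $\mathfrak m_\chi$ is the maximal ideal of $\Omega[\Lambda]$
generated by the elements $[w]-\chi(w)$. By the Chinese Remainder Theorem, $\vartheta=\sum_{\chi\in X}\vartheta_\chi$
with $\vartheta_\chi$ killed by $\mathfrak m_\chi^c$. All $c$-fold differences of $\chi^{-1}\vartheta_\chi$ vanish,
so this function is a polynomial of degree less than $c$.

We have found a nonzero tuple $(\phi_\chi)$ satisfying \eqref{exppoly} for those $y$ which lie in $\Lambda$.
The tuples with this property form a subspace of a fixed finite dimensional $\Omega$-vector space, and the subspace
shrinks as $\Lambda$ grows. Since $S_t$ is an increasing union of such subgroups $\Lambda$, some nonzero tuple
works for all of them. This proves the claim.

\smallskip
{\it Step 3: separating the characters.}
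As $(a,b)$ runs over any Zariski dense subset of $\QQ^2$, the spaces $Y_{a,b}$ span $S_t$.
For if a linear functional $\lambda$ vanishes on all of them, then $\lambda(D_{a,b}^mw)$ is the zero polynomial in $(a,b)$
for each $w\in S_{t-\mu}$. So $\lambda$ vanishes on every $Y_{a,0}$, and $\lambda=0$ by Lemma \ref{LemDegree} with $d=1$.

Two distinct characters of $S_t$ therefore cannot agree on $Y_{a,b}$ for a Zariski dense set of pairs $(a,b)$.
So there is a nonempty Zariski open set $\mathcal U\subseteq\QQ^2$ on which $b\neq0$ and the elements of $X$ have
distinct restrictions to $Y_{a,b}$. For such $(a,b)$ and for $v\in C_{a,b}$, the terms of \eqref{exppoly}
are functions on $Y_{a,b}$ killed by powers of distinct maximal ideals of $\Omega[Y_{a,b}]$.
Hence each term is zero.

Take a nonzero homogeneous component of one of the $\phi_\chi$, of degree $d<c$, and let
$\Phi:(S_t)^d\to E_c\otimes\Omega$ be its polarization. Then $\Phi$ is a nonzero multilinear map.
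Since $Y_{a,b}$ is a linear subspace, what we just proved gives
$$\Phi\big(D_{a,b}^mw_1,\ldots,D_{a,b}^mw_d\big)\big(a+b/\sigma,\ a+\sigma,\ v_3,\ldots,v_c\big)=0$$
for $(a,b)\in\mathcal U$, $w_i\in S_{t-\mu}$, $\sigma\in\QQ\setminus\{0\}$ and $v_i\in\QQ$.
The left side is a polynomial in $(a,b)$, so the equation also holds for $b=0$. As $\sigma$ is arbitrary, we get
$$\Phi(y_1,\ldots,y_d)(a,v_2,\ldots,v_c)=0\quad\text{for all } a,v_2,\ldots,v_c\in\QQ \text{ and } y_i\in Y_{a,0}.$$
For fixed $v_2,\ldots,v_c$, Lemma \ref{LemDegree} applies to $\lambda_a=\Phi(\,\cdot\,)(a,v_2,\ldots,v_c)$.
We conclude that $\Phi=0$, which is a contradiction.
\end{proof}

We now attach to each rational number a {\it label} in $S_t$. Fix a function $f:\QQ\to S_t$ with the following property.
\begin{enumerate}
\item[($*$)] For all $a,b\in\QQ$ with $b\neq0$ and all $\gamma_1,\gamma_2\in S_t$, there are infinitely many
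$(v_1,v_2)\in\QQ^2$ with $(v_1-a)(v_2-a)=b$, $f(v_1)=\gamma_1$ and $f(v_2)=\gamma_2$.
\end{enumerate}
To construct $f$, list the countably many quadruples $(a,b,\gamma_1,\gamma_2)$ so that each occurs infinitely often.
At each entry of the list, choose a rational point on the corresponding hyperbola whose coordinates are distinct and
not yet labeled, and give them the labels $\gamma_1$ and $\gamma_2$. Only finitely many points are excluded at each stage.
Numbers which are never chosen get the label $0$. Note that every fiber of $f$ is infinite.

For $v\in\QQ^N$ put $y_v=f(v_1)+\cdots+f(v_N)\in S_t$, and let
$$W=\{v\in\QQ^N:\text{the polynomial $y_v$ vanishes to order at least $m$ at the point $v$}\}.$$
In particular, $v\in W$ if $y_v=0$, or if $y_v\in Y_{a,b}$ and $(v_k-a)(v_l-a)=b$ for some $k\neq l$.

Call a function $\psi$ on $\QQ^N$ {\it split} if $\psi=\psi_1+\cdots+\psi_N$, where $\psi_k$ is a polynomial of degree
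less than $n$ in the $k$th variable whose coefficients are arbitrary functions of the other variables.

\begin{proposition}\label{PropRigid}
A split function $\psi:\QQ^N\to\QQ$ which vanishes on $W$ is zero.
\end{proposition}

\begin{proof}
By a {\it cluster} we mean a set $U$ of $n+1$ rational numbers with a common label $f(U)$.
Let $\delta_k^U$ be the $n$th divided difference in the $k$th variable with nodes $U$.
It is a linear combination of the substitutions $v_k=w$ for $w\in U$, and it vanishes on a function of $v_k$ exactly when
that function agrees on $U$ with a polynomial of degree less than $n$.
We prove by induction on $c\geq1$ that for every $J\subseteq\{1,\ldots,N\}$ with $|J|=c$, and all clusters $U_k$
($k\notin J$), the function
$$\theta=\Big(\prod_{k\notin J}\delta_k^{U_k}\Big)\psi$$
on $\QQ^J$ is zero. The case $c=N$ is the proposition.

To simplify notation, say $J=\{1,\ldots,c\}$, and put $y_0=\sum_{k>c}f(U_k)$.
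Since $\delta_k^{U_k}\psi_k=0$, we have $\theta=\theta_1+\cdots+\theta_c$, where $\theta_k$ is a polynomial of degree
less than $n$ in the $k$th variable. Moreover, $\theta(v_1,\ldots,v_c)$ is a linear combination of values of $\psi$
at points $v=(v_1,\ldots,v_N)$ with
\begin{equation}\label{labelsum}
y_v=y_0+f(v_1)+\cdots+f(v_c).
\end{equation}
If $c=1$, then $\theta$ is a polynomial. By \eqref{labelsum} it vanishes on the infinite set $f^{-1}(-y_0)$, so it is zero.

Now let $c\geq2$. For each $\gamma\in S_t$ choose $n$ numbers with label $\gamma$, and let $L_k^\gamma$ be
Lagrange interpolation in the $k$th variable at these numbers. For $\gamma_1,\ldots,\gamma_c\in S_t$ put
$$\Theta(\gamma_1,\ldots,\gamma_c)=L_1^{\gamma_1}\cdots L_c^{\gamma_c}\,\theta\in E_c.$$
The operators $L_k^{\gamma_k}$ commute, and $L_k^{\gamma_k}\theta_k=\theta_k$. So the contribution of $\theta_k$ to $\Theta$
does not depend on $\gamma_k$.

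By induction, $\delta_k^U\theta=0$ for every $k\leq c$ and every cluster $U$. Hence $L_k^\gamma\theta$ and $\theta$
agree at all points whose $k$th coordinate has label $\gamma$. It follows that $\theta$ agrees with the polynomial
$\Theta(\gamma_1,\ldots,\gamma_c)$ on the set $f^{-1}(\gamma_1)\times\cdots\times f^{-1}(\gamma_c)$.

Suppose $b\neq0$ and $y_0+\gamma_1+\cdots+\gamma_c\in Y_{a,b}$. By \eqref{labelsum} and the vanishing of $\psi$ on $W$,
the function $\theta$ vanishes on
$$C_{a,b}\cap\big(f^{-1}(\gamma_1)\times\cdots\times f^{-1}(\gamma_c)\big).$$
By ($*$), this set is the product of an infinite subset of an irreducible conic with $c-2$ infinite subsets of $\QQ$.
So it is Zariski dense in $C_{a,b}$, and $\Theta(\gamma_1,\ldots,\gamma_c)$ vanishes on $C_{a,b}$.
Thus the function $\Theta(\gamma_1-y_0,\gamma_2,\ldots,\gamma_c)$ satisfies both hypotheses of Lemma \ref{LemLabels}.
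We conclude that $\Theta=0$, and hence $\theta=0$.
\end{proof}

Only finitely many points of $W$ are needed to force vanishing at a given point.

\begin{corollary}\label{CorRelation}
For each $v^*\in\QQ^N$ there are a finite set $W_0\subseteq W$ and rational numbers $c_w$ such that
\begin{equation}\label{relation}
\psi(v^*)=\sum_{w\in W_0}c_w\,\psi(w)
\end{equation}
for every split function $\psi$ with values in a field of characteristic $0$.
\end{corollary}

\begin{proof}
Let $\mathcal V$ be the $\QQ$-vector space with a basis element $\varepsilon(L,i)$ for each line $L\subset\QQ^N$
parallel to a coordinate axis and each $0\leq i<n$. For $v\in\QQ^N$, let $L_k(v)$ be the line through $v$
in the $k$th direction, and put
$$\langle v\rangle=\sum_{k=1}^N\sum_{i=0}^{n-1}v_k^i\,\varepsilon(L_k(v),i).$$
The split functions with values in a field are exactly the functions $v\mapsto\xi(\langle v\rangle)$,
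where $\xi$ is a $\QQ$-linear map from $\mathcal V$ to that field. By Proposition \ref{PropRigid}, every linear functional
on $\mathcal V$ which kills $\langle w\rangle$ for all $w\in W$ also kills $\langle v^*\rangle$.
So $\langle v^*\rangle$ is a finite linear combination of these vectors, and this gives \eqref{relation}.
\end{proof}

We can now construct the points.

\begin{proposition}\label{PropPoints}
Let $\KK$ have characteristic $0$. There are finite sets $Z_1,Z_2\subset\PP^N$ of rational points,
a point $p_0$, an integer $s$, and forms $G$ of degree $s$ and $F$ of degree $s+t$, with the following properties.
\begin{enumerate}
\item[(a)] $G\in I(Z_1)^{(N)}$ and $F\in I(Z_1)^{(N-1)}\cap I(Z_2)^{(m)}$.
\item[(b)] Neither $x_0$ nor $F$ nor $G$ vanishes at $p_0$.
\item[(c)] Let $k\geq1$ with $Nk\leq m$. Then every form in $I(Z_1\cup Z_2)^{(Nk-N+1)}$ of degree less than
$ks+n-Nm$ vanishes at $p_0$.
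\end{enumerate}
\end{proposition}

\begin{proof}
Choose $v^*\in\QQ^N$ with distinct coordinates whose labels are the constant polynomials $1,0,\ldots,0$.
Thus $y_{v^*}=1$. Let $p_0=\pi(v^*)$, and take $W_0$ as in Corollary \ref{CorRelation}.
Let $V\subset\QQ$ be the finite set of all coordinates of the points of $W_0\cup\{v^*\}$, and let $s=m|V|$.
Choose a set $B\subset\QQ\setminus V$ with $s$ elements, and put $P(T)=\prod_{a\in B}(T-a)$. Define
$$Z_1=\{\pi(v):v\in B^N,\ \Delta(v)\neq0\},\qquad Z_2=\{\pi(v):v\in W_0,\ \Delta(v)\neq0\}.$$

By the Chinese Remainder Theorem there is a polynomial $Q(T)=\sum_{i<s}Q_iT^i$, with coefficients $Q_i\in S_t$, such that
\begin{equation}\label{Hermite}
Q(T)\equiv f(a)\,P(T)\pmod{(T-a)^m}\quad\text{for every } a\in V.
\end{equation}
Put
$$G=\prod_{k=1}^NP(u_k)\in S_s,\qquad F=\sum_{k=1}^NQ(u_k)\prod_{l\neq k}P(u_l)\in S_{s+t}.$$
As in \S\ref{bkgrnd}, we regard these as forms of degrees $s$ and $s+t$.

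At a point of $B^N$ every $P(u_l)$ vanishes. So $G$ has order $N$ there and $F$ has order at least $N-1$.
At a point $v\in V^N$, the congruences \eqref{Hermite} show that $F-y_vG$ vanishes to order at least $m$.
For $v\in W_0$ the polynomial $y_v$ vanishes to order at least $m$ at $v$, and hence so does $F$.
For $v=v^*$ we get $F(v^*)=G(v^*)\neq0$. This proves (a) and (b).

For (c), let $H$ be such a form, viewed as a symmetric polynomial, and let $H'=\Delta^mH$.
Then $H'$ has degree less than $ks+n$ in each variable. It vanishes at every point of $W_0$, and it vanishes to order
at least $Nk-N+1$ at every point of $B^N$. (The factor $\Delta^m$ takes care of the points with a repeated coordinate.)
The common zeros of $P(u_1),\ldots,P(u_N)$ are the points of $B^N$, and at each of them these polynomials
are local coordinates. A monomial of degree $N(k-1)+1$ in $N$ variables is divisible by the $k$th power of one of them.
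Hence $H'$ lies in the ideal $(P(u_1)^k,\ldots,P(u_N)^k)$ locally everywhere, and therefore globally.

As in the proof of the Combinatorial Nullstellensatz \cite{Al}, divide $H'$ by $P(u_1)^k$,
divide the remainder by $P(u_2)^k$, and so on. No division raises the degree in any variable.
The last remainder lies in the ideal above and has degree less than $ks$ in each variable, so it is zero.
Thus $H'=\sum_iK_iP(u_i)^k$, where $K_i$ has degree less than $n$ in $u_i$. Consequently
$$\frac{H'}{G^k}=\sum_{i=1}^N\frac{K_i}{\prod_{l\neq i}P(u_l)^k}.$$
The $i$th term is a polynomial of degree less than $n$ in $u_i$. If we define it to be $0$ where its denominator vanishes,
the right side becomes a split function which agrees with $H'/G^k$ on $V^N$.
It vanishes on $W_0$, so by \eqref{relation} it vanishes at $v^*$. Since $\Delta(v^*)\neq0$, we obtain $H(p_0)=0$.
\end{proof}

\begin{theorem}\label{MT}
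Let $\KK$ have characteristic $0$, and let $N\geq2$, $r_0\geq2$ and $j\geq0$. There is a finite set
$Z\subset\PP^N$ of rational points whose ideal $I=I(Z)$ has the following properties.
\begin{enumerate}
\item[(a)] $M^jI^{(Nr-1)}\not\subseteq\overline{I^r}$ for all $2\leq r\leq r_0$.
\item[(b)] More generally, if $q\geq2$ and $k_1,\ldots,k_q$ are positive integers with sum $r\leq r_0$, then
$$M^jI^{(Nr-1)}\not\subseteq\overline{I^{(Nk_1-N+1)}\cdots I^{(Nk_q-N+1)}}.$$
\end{enumerate}
These containments also fail if the integral closures are taken in $\widehat R$.
\end{theorem}

\begin{proof}
Part (a) is the case $k_1=\cdots=k_q=1$ of (b). To prove (b), apply Proposition \ref{PropPoints} with
$$m=Nr_0,\qquad n=j+(N^3+2N)m+1,$$
and let $Z=Z_1\cup Z_2$. The form $G^{r-1}F$ vanishes to order at least $N(r-1)+(N-1)=Nr-1$ on $Z_1$,
and to order at least $m\geq Nr$ on $Z_2$. Hence $H=x_0^jG^{r-1}F$ lies in $M^jI^{(Nr-1)}$.
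It does not vanish at $p_0$, and
$$\deg H=rs+j+n+N^3m<rs+2(n-Nm)\leq\sum_{i=1}^q(k_is+n-Nm).$$
The result now follows from Proposition \ref{PropPoints}(c) and Lemma \ref{LemBasePoint}.
\end{proof}

Taking $N=3$ and $r=2$ gives a set of points in $\PP^3$ with $I^{(5)}\not\subseteq I^2$, which answers the question
of \cite{HS}. The question of \cite{SS} has a negative answer for every $N\geq3$ and $r\geq2$.
Part (b) says that the exponent on the left side of \eqref{Johnson} cannot be lowered when $q\geq2$ and $a_i=N(k_i-1)$.
We also obtain a complete list of the containments $I^{(m)}\subseteq I^r$ that follow from the bigheight alone.

\begin{corollary}\label{CorUniform}
Let $\KK$ have characteristic $0$, and let $2\leq h\leq N$, $r\geq2$ and $m\geq1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $m\geq hr$.
\item[(b)] $I^{(m)}\subseteq I^r$ for every homogeneous radical ideal $I\subset\KK[\PP^N]$ of bigheight $h$.
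\item[(c)] $I^{(m)}\subseteq\overline{I^r}$ for every homogeneous radical ideal $I\subset\KK[\PP^N]$ of bigheight $h$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{ELSHH}, (a) implies (b), and clearly (b) implies (c). Suppose $m<hr$.
Theorem \ref{MT} gives an ideal $J\subset\KK[\PP^h]$ of points and a form $H\in J^{(m)}$ which is not in $\overline{J^r}$.
The ideal $I=J\,\KK[\PP^N]$ is radical of bigheight $h$, and $H\in I^{(m)}$.
Setting $x_{h+1},\ldots,x_N$ equal to $0$ shows that $H\notin\overline{I^r}$. So (c) fails.
\end{proof}

\section{Grifo's Conjecture and prime ideals}

Grifo \cite[Conjecture 2.1]{G} conjectured that a radical ideal of bigheight $h$ in a regular ring satisfies
$I^{(hr-h+1)}\subseteq I^r$ for $r\gg0$. This conjecture is the main application considered in \cite{HKZ},
and it is now a theorem \cite[Theorem 1.2]{BHM}. It is natural to ask, as in \cite[\S4]{BGHN},
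whether the point at which the containment begins can be bounded in terms of the ring alone.
No such bound exists, even for the weakest possible improvement of \eqref{ELSHH}.

\begin{corollary}\label{CorGrifo}
Let $\KK$ have characteristic $0$ and let $N,r_0\geq2$. There is a radical ideal $I$ of points in $\PP^N$ such that,
for $2\leq r\leq r_0$, we have $I^{(m)}\subseteq I^r$ if and only if $m\geq Nr$.
For this ideal, $N-\frac{1}{r_0}\leq\rho(I)<N$.
\end{corollary}

\begin{proof}
The first statement and the lower bound follow from \eqref{ELSHH} and Theorem \ref{MT}(a).
The upper bound is \cite[Theorem 1.2]{BHM}.
\end{proof}

One might still hope to improve \eqref{ELSHH} for prime ideals. The first case is Huneke's question of whether
$\mathfrak p^{(3)}\subseteq\mathfrak p^2$ for primes of height $2$ in a regular local ring \cite[Question 1.2]{G}.
However, a union of lines through the origin is analytically equivalent to a singularity of an irreducible curve,
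so Theorem \ref{MT} carries over to primes.

\begin{theorem}\label{ThmPrime}
Let $\KK$ have characteristic $0$ and let $N,r_0\geq2$. The regular local ring $R_M$, of dimension $N+1$,
has a prime ideal $\mathfrak p$ of height $N$ with $\mathfrak p^{(Nr-1)}\not\subseteq\overline{\mathfrak p^r}$
for all $2\leq r\leq r_0$.
\end{theorem}

\begin{proof}
Let $Z=\{p_1,\ldots,p_q\}$ and $I=I(Z)$ be as in the proof of Theorem \ref{MT}, with $j=0$.
Regard each $p_i$ as a vector with first coordinate $1$. Choose $\beta=(\beta_0,\ldots,\beta_N)\in\KK[T]^{N+1}$ with
$$\beta\equiv(T-i)\,p_i\pmod{(T-i)^{q+1}}\quad\text{for }1\leq i\leq q.$$
Since $\beta_0$ has simple zeros at $1,\ldots,q$, we may also require $\beta_1\equiv1$ modulo $\beta_0/\prod_i(T-i)$.
Then $1,\ldots,q$ are the only common zeros of $\beta_0,\ldots,\beta_N$.
The map $R\to\KK[T]$ given by $x_k\mapsto\beta_k$ is finite, so its kernel is a prime of height $N$ contained in $M$.
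Let $\mathfrak p$ be the extension of this prime to $R_M$.
By flatness, $\mathfrak p\widehat R$ is the kernel of $\widehat R\to\KK[T]\otimes_R\widehat R=\prod_i\KK[[T-i]]$.
It thus consists of the power series $H$ with $H(\beta(i+T))=0$ for all $i$.

Write $\beta(i+T)=Tp_i+\sum_{d>q}T^db_{i,d}$. Since $q$ points impose independent conditions on forms of degree $d>q$,
there are $(N+1)$-tuples $\sigma_d$ of forms of degree $d$ with $\sigma_d(p_i)=b_{i,d}$ for all $i$.
Put $\sigma=(x_0,\ldots,x_N)+\sum_{d>q}\sigma_d$. Then $\sigma(Tp_i)=\beta(i+T)$.
Hence the automorphism $H\mapsto H\circ\sigma$ of $\widehat R$ carries $\mathfrak p\widehat R$ onto $I\widehat R$.

Let $J$ be either $\mathfrak p$ or $IR_M$, so that $J$ and $J\widehat R$ are radical.
Then $J^{(m)}\widehat R=(J\widehat R)^{(m)}$ for all $m$. Indeed, by flatness $J^{(m)}\widehat R$ has the same associated
primes as $J\widehat R$ \cite[Theorem 23.2]{Mat}, and at each of these primes it agrees with $J^m\widehat R$.
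So a containment $\mathfrak p^{(Nr-1)}\subseteq\overline{\mathfrak p^r}$ would make $I^{(Nr-1)}$ integral over
$I^r\widehat R$. For $2\leq r\leq r_0$ this contradicts Theorem \ref{MT}.
\end{proof}

\section{Examples and questions}

\begin{example}
Neither part of $Z=Z_1\cup Z_2$ accounts for the failure of containment by itself.
Both $F$ and $G$ lie in $I(Z_1)$, and $F\in I(Z_2)^{(Nr_0)}\subseteq I(Z_2)^{r_0}$ by \eqref{ELSHH}.
So for $2\leq r\leq r_0$ the form $G^{r-1}F$ lies in $I(Z_1)^r\cap I(Z_2)^r$,
although it is not integral over $(I(Z_1)\cap I(Z_2))^r$.
\end{example}

\begin{remark}\label{RemCharp}
Theorem \ref{MT} cannot hold in every characteristic. If $\KK$ has characteristic $p$ and $r$ is a power of $p$,
then $I^{(Nr-N+1)}\subseteq I^r$ for every radical ideal of points in $\PP^N$ \cite[Example 8.4.4]{Primer}.

On the other hand, for fixed $N$, $r_0$ and $j$ the theorem holds for all but finitely many $p$, with points defined
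over the prime field. The construction uses only finitely many rational numbers: the elements of $V\cup B$,
the $c_w$, and the coefficients of $Q$ and of the labels $f(a)$ for $a\in V$.
Suppose $p$ divides none of their denominators and the elements of $V\cup B$ remain distinct modulo $p$.
Then the relation $\langle v^*\rangle=\sum_wc_w\langle w\rangle$, the congruences \eqref{Hermite},
and the vanishing of $y_w$ to order $m$ at each $w\in W_0$ all reduce modulo $p$.
The remaining steps in the proofs of Proposition \ref{PropPoints} and Theorem \ref{MT} do not depend on the characteristic.
\end{remark}

\begin{question}
Let $\KK$ have characteristic $p$. For which $r$ does $I^{(Nr-1)}\subseteq I^r$ hold for all radical ideals of points in $\PP^N$?
\end{question}

Theorem \ref{MT}(b) covers only some of the containments \eqref{Johnson}. The restriction arises because
the multiplicities of the powers of $G$ on $Z_1$ are multiples of $N$.

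\begin{question}
In characteristic $0$, is \eqref{Johnson} optimal for all $q\geq2$ and all $a_1,\ldots,a_q\geq0$?
\end{question}

Let $\alpha(J)$ be the least degree of a nonzero form in $J$. Our argument compares degrees only among forms
which are nonzero at $p_0$, so it leaves the following open.

\begin{question}
Given $N,r\geq2$, is there a radical ideal $I$ of points in $\PP^N$, in characteristic $0$,
with $\alpha(I^{(Nr-1)})<r\alpha(I)$?
\end{question}

Finally, the only step of the construction which is not explicit is the choice of $W_0$.
It can be found in principle by listing the points of $W$ until $\langle v^*\rangle$ lies in the span of the corresponding
vectors. Corollary \ref{CorRelation} shows that this search ends, but it gives no bound.

\begin{question}
In characteristic $0$, what is the least number of points in $\PP^3$ whose ideal has $I^{(5)}\not\subseteq I^2$?
\end{question}

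\begin{thebibliography}{DHNSST}

\bibitem[Al]{Al}
N.\ Alon,
{\em Combinatorial Nullstellensatz},
Combin. Probab. Comput. 8 (1999), 7--29.

\bibitem[B+]{Primer}
T.\ Bauer, S.\ Di Rocco, B.\ Harbourne, M.\ Kapustka, A.\ Knutsen, W.\ Syzdek and T.\ Szemberg,
{\em A primer on Seshadri constants},
Contemp. Math. 496 (2009), 33--70.

\bibitem[BGHN]{BGHN}
S.\ Bisui, E.\ Grifo, H.T.\ H\`a and T.T.\ Nguy\~{\^e}n,
{\em Chudnovsky's conjecture and the stable Harbourne--Huneke containment},
Trans. Amer. Math. Soc. Ser. B 9 (2022), 371--394 (arXiv:2004.11213).

\bibitem[BHM]{BHM}
S.\ Bisui, T.H.\ H\`a and D.\ Mahato,
{\em Stable Harbourne conjecture and expected resurgence},
preprint, 2026 (arXiv:2612.03012).

\bibitem[BH]{BH}
C.\ Bocci and B.\ Harbourne,
{\em Comparing powers and symbolic powers of ideals},
J. Algebraic Geom. 19 (2010), 399--417 (arXiv:0706.3707).

\bibitem[DHNSST]{DHNSST}
M.\ Dumnicki, B.\ Harbourne, U.\ Nagel, A.\ Seceleanu, T.\ Szemberg and H.\ Tutaj-Gasi\'nska,
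{\em Resurgences for ideals of special point configurations in $\PP^N$ coming from hyperplane arrangements},
J. Algebra 443 (2015), 383--394 (arXiv:1404.4957).

\bibitem[DST]{DST}
M.\ Dumnicki, T.\ Szemberg and H.\ Tutaj-Gasi\'nska,
{\em Counterexamples to the $I^{(3)}\subset I^2$ containment},
J. Algebra 393 (2013), 24--29 (arXiv:1301.7440).

\bibitem[ELS]{ELS}
L.\ Ein, R.\ Lazarsfeld and K.\ Smith,
{\em Uniform bounds and symbolic powers on smooth varieties},
Invent. Math. 144 (2001), 241--252.

\bibitem[G]{G}
E.\ Grifo,
{\em A stable version of Harbourne's Conjecture and the containment problem for space monomial curves},
J. Pure Appl. Algebra 224 (2020) (arXiv:1809.06955).

\bibitem[HKZ]{HKZ}
B.\ Harbourne, J.\ Kettinger and F.\ Zimmitti,
{\em Extreme values of the resurgence for homogeneous ideals in polynomial rings},
J. Pure Appl. Algebra 226 (2022).

\bibitem[HS]{HS}
B.\ Harbourne and A.\ Seceleanu,
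{\em Containment counterexamples for ideals of various configurations of points in $\PP^N$},
J. Pure Appl. Algebra 219 (2015), 1062--1072 (arXiv:1306.3668).

\bibitem[HoHu]{HoHu}
M.\ Hochster and C.\ Huneke,
{\em Comparison of symbolic and ordinary powers of ideals},
Invent. Math. 147 (2002), 349--369.

\bibitem[J]{J}
M.R.\ Johnson,
{\em Containing symbolic powers in regular rings},
Comm. Algebra 42 (2014), 3552--3557.

\bibitem[LS]{LS}
M.\ Laczkovich and G.\ Sz\'ekelyhidi,
{\em Harmonic analysis on discrete Abelian groups},
Proc. Amer. Math. Soc. 133 (2005), 1581--1586.

\bibitem[Le]{Le}
M.\ Lefranc,
{\em Analyse spectrale sur $Z_n$},
C. R. Acad. Sci. Paris 246 (1958), 1951--1953.

\bibitem[Mat]{Mat}
H.\ Matsumura,
Commutative Ring Theory,
Cambridge University Press, Cambridge, 1986.

\bibitem[SS]{SS}
T.\ Szemberg and J.\ Szpond,
{\em On the containment problem},
Rend. Circ. Mat. Palermo (2) 66 (2017), 233--245 (arXiv:1601.01308).

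\end{thebibliography}

\end{document}
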